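\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}} \newcommand{\BZ}{\mathbb{Z}} \newcommand{\BF}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}} \newcommand{\CD}{\mathcal{D}} \newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}} \newcommand{\CO}{\mathcal{O}} \newcommand{\CV}{\mathcal{V}}
\newcommand{\ff}{\mathfrak{f}} \newcommand{\fm}{\mathfrak{m}}
\newcommand{\ab}{\mathrm{ab}} \newcommand{\tor}{\mathrm{tor}}
\newcommand{\Gal}{\mathrm{Gal}} \newcommand{\End}{\mathrm{End}} \newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\GL}{\mathrm{GL}} \newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}} \newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\diag}{\mathrm{diag}} \newcommand{\dv}{\mathrm{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
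\numberwithin{equation}{section}

\begin{document}

\title{Torsion points of bounded degree on modular Jacobian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a torsion point of $J_0(N)$ defined over any number field of degree $d$. We prove that the order of $P$ modulo the cuspidal subgroup is bounded by a polynomial in $d$, independently of $N$, and that its prime divisors are at most $d+1$. Modulo the points defined over abelian fields we obtain the bound $d^{1+\epsilon}$, whose exponent is optimal, uniformly for all abelian varieties over $\BQ$ with real multiplication. For $J_1(N)$ the corresponding statement fails, and at large primes the failure is caused exactly by modular forms of weight one.
\end{abstract}

\maketitle

\section{Introduction}

Let $J_0(N)$ be the Jacobian of the modular curve $X_0(N)$ over $\BQ$, and let $\CC_0(N)$ be the subgroup generated by the differences of cusps. This is a finite group whose points are defined over $\BQ^{\ab}$. It is known to account for the torsion of $J_0(N)$ in the following cases.
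\begin{itemize}
\item The equality $J_0(N)(\BQ)_\tor=\CC_0(N)(\BQ)$ was proved by Mazur for prime $N$ \cite{M}, by Ohta away from $6$ for square-free $N$ \cite{Oh}, and by Yoo at the primes $\ell\geq5$ with $\ell^2\nmid N$ \cite{Y}.
\item Najman, Nie, Wei, Zhu and Zou have recently proved this equality for every $N$ \cite{N}.
\item For odd cube-free $N$ and certain quadratic characters $\chi$, Ren proved that the $\chi$-part of the torsion is cuspidal away from a set of primes depending on $N$ \cite{R}. For $J_1(N)$ over $\BQ(\mu_m)$ with $m\mid N$, the torsion is cuspidal away from $m\varphi(m)$ \cite{N}.
\end{itemize}
These results concern abelian fields, and beyond $\BQ$ the excluded primes depend on the level or on the conductor. Ren \cite{R} asks what part $\CC_0(N)$ plays in the group of \emph{all} torsion points. The torsion of $J_0(N)$ is unbounded in $N$ already over $\BQ$, in contrast with Merel's theorem on elliptic curves \cite{Me}. Our answer is that the cusps are the only reason: modulo $\CC_0(N)$, the exponent of the torsion is uniformly bounded over all number fields of a given degree.

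Throughout the introduction, $K$ is a number field of degree $d$ with Galois closure $L$. We put $K_0=K\cap\BQ^\ab$ and $d_0=[K_0:\BQ]$, and we write $w(K)$ for the number of roots of unity in $K$.

\begin{thm}\label{main}
Let $N\geq1$, and let $n$ be the exponent of $J_0(N)(K)_\tor/\CC_0(N)(K)$. Then:
\begin{enumerate}
\item $n\leq Cd^{11}$ for an absolute constant $C$;
\item every prime divisor of $n$ is at most $d+1$;
\item $n$ divides $6\,w(K)\,w(L)\,(2d_0)^8$.
\end{enumerate}
\end{thm}

Part (2) is best possible. If $\ell\geq5$ and $N\equiv1\pmod\ell$ are primes, then the Shimura subgroup of $J_0(N)$ contains a non-cuspidal point of order $\ell$ and degree $\ell-1$. By (3), the group $J_0(N)(K)[\ell^\infty]$ is cuspidal for all $N$ as soon as $\ell\nmid 6d_0w(L)$. For a quadratic field this covers every $\ell\geq5$, and so contains the theorem of \cite{R}. We do not claim that the exponent $11$ is optimal, and we do not determine the quotient itself.

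For the contribution of non-abelian fields we do obtain the optimal exponent, and in greater generality. Say that an abelian variety over $\BQ$ has \emph{real multiplication} if it is $\BQ$-isogenous to a product of varieties $A_i$ such that $\End_\BQ(A_i)\otimes\BQ$ contains a totally real field of degree $\dim A_i$. Every $J_0(N)$ has this property.

\begin{thm}\label{RM}
Let $A/\BQ$ have real multiplication, and let $n_0$ be the exponent of $A(K)_\tor/A(K_0)_\tor$. Then $n_0$ divides $w(L)$, its prime divisors are at most $d+1$, and
\[n_0\leq C_\epsilon\, d^{1+\epsilon}\qquad\text{for every }\epsilon>0,\]
where $C_\epsilon$ depends only on $\epsilon$.
\end{thm}

The exponent cannot be lowered. The curve $X_0(32)$ has complex multiplication, and for every large prime $\ell\equiv1\pmod4$ it has a point of order $\ell$ and degree at most $2(\ell-1)$ which is not defined over $\BQ^\ab$. For a fixed abelian variety, a bound of the shape $d^{1+\epsilon}$ is due to Serre \cite{Se2}. For elliptic curves over $\BQ$, uniform polynomial bounds are due to Clark and Pollack \cite{CP}. The point of Theorem~\ref{RM} is that the constant depends neither on $A$ nor on its dimension.

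Theorem~\ref{main} does not extend to $J_1(N)$, and we can identify the obstruction. Let $\CC_1(N)$ be the cuspidal subgroup of $J_1(N)$. Say that $K$ \emph{carries a form of weight one} if the Artin representation of some cuspidal newform of weight one has a nonzero vector fixed by $\Gal(\overline\BQ/K)$. Complex cubic fields do so, and totally real fields do not.

\begin{thm}\label{one}
\begin{enumerate}
\item If $K$ carries no form of weight one, then for all primes $\ell$ outside a finite set depending only on $K$, we have $J_1(N)(K)[\ell^\infty]\subseteq\CC_1(N)$ for every $N$.
\item If $K$ carries a form of weight one and level $N_0$, then for every large prime $\ell$ the group $J_1(N_0\ell)(K)$ contains a point of order $\ell$ outside $\CC_1(N_0\ell)$.
\end{enumerate}
\end{thm}

The proof of Theorem~\ref{main} has three steps.
\begin{enumerate}
\item By the Cayley--Hamilton identity, a torsion point that is not defined over $\BQ^\ab$ forces roots of unity into the field generated by its conjugates. To count the conjugates, we use scalar elements of the Galois image at the residually irreducible primes and unipotent elements at the Eisenstein primes. We then show that these contributions are nearly independent.
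\item To a torsion point over an abelian field and a Dirichlet character we attach an infinite product. Hecke relations determine almost all of its exponents, and level lowering determines the remaining ones, even when the character is wildly ramified at the prime under consideration.
\item These exponents are those of a modular unit. The unbounded denominators theorem \cite{CDT} then shows that a controlled multiple of the point is cuspidal.
\end{enumerate}
The idea of studying torsion points through product exponents and \cite{CDT} is due to \cite{N}, where it is carried out over $\BQ$, and we quote their theorem for the trivial character. The level lowering follows the pattern of Atkin--Lehner \cite{AL} and Mazur \cite{M}.

Section 2 collects the results that we quote. Section 3 proves Theorem~\ref{RM}. Section 4 studies product expansions, which are applied to abelian fields in \S5. Theorems \ref{main} and \ref{one} are proved in \S6.
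\medskip

\textbf{Notations}:

$G=\Gal(\overline\BQ/\BQ)$, and $\omega:G\to\widehat\BZ^\times$ is the cyclotomic character.

$x\mapsto x^*$ is the anti-involution of $\widehat\BZ[G]$ with $g^*=\omega(g)g^{-1}$, and $t(x)=x+x^*$.

$\nu(n)$ is the number of distinct prime divisors of $n$.

$\CH$ is the upper half-plane, and $q=e^{2\pi iz}$ for $z\in\CH$.

\section{Preliminaries}

\subsection{}
Let $A_i/\BQ$ have an action of a totally real field $F_i$ of degree $\dim A_i$. Its rational $\ell$-adic Tate module is free of rank two over $F_i\otimes\BQ_\ell$, with determinant $\omega$ (see \cite{Ri}). So $t(g)$ acts on it as the trace of $g$. Hence, if $A$ has real multiplication,
\begin{equation}\label{central}
t(g)\text{ commutes with the action of }G\text{ on }A(\overline\BQ)_\tor\text{ for all }g\in G.
\end{equation}

For a function $f$ on $\CH$, put $V_mf(z)=f(mz)$ and, if $f$ has period one, $U_pf(z)=\prod_{j\bmod p}f((z+j)/p)$. Let $T_p$ (for $p\nmid N$) and $U_p$ (for $p\mid N$) be the Hecke correspondences of $X_0(N)$ that act on functions by $f\mapsto U_pf\cdot V_pf$ and $f\mapsto U_pf$. Let $p\neq\ell$ be primes, $v=v_p(N)$, $\phi$ a Frobenius element at $p$, and $\sigma$ an element of an inertia group at $p$. On $J_0(N)[\ell^\infty]$ we have
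\begin{align}
&T_p=t(\phi),\qquad \sigma=1 &&\text{if }p\nmid N,\label{ES}\\
&U_p^v\,(U_p^2-t(\phi)U_p+p)=0,\qquad U_p^v\,(\sigma-1)^2=0 &&\text{if }p\mid N.\label{bad}
\end{align}
The first line is the Eichler--Shimura relation together with good reduction. The second can be checked on the part of the rational Tate module belonging to a newform of level $N'\mid N$. There $U_p$ is killed by $X^v(X^2-a_pX+p)$, $X^v(X-a_p)$ or $X^v$, according as $v_p(N')$ is $0$, $1$ or larger \cite{AL}. In the first case $t(\phi)=a_p$ and $\sigma=1$. In the second case $a_p^2=1$, $t(\phi)=a_p(1+p)$ and $\sigma$ is unipotent \cite{Ca}.

\subsection{}
We use the following two theorems.

\begin{thm}[{\cite[Theorems 1.1 and 1.7]{N}}]\label{NN}
\begin{enumerate}
\item $J_0(N)(\BQ)_\tor\subseteq\CC_0(N)$ for every $N$.
\item If $m\mid N$ and $\ell\nmid m\varphi(m)$, then $J_1(N)(\BQ(\mu_m))[\ell^\infty]\subseteq\CC_1(N)$.
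\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.0.1 and Remark 6.3.1]{CDT}}]\label{UBD}
A holomorphic modular form of integral weight for a subgroup of finite index in $\SL_2(\BZ)$, whose Fourier coefficients at $\infty$ are algebraic integers of a number field, is modular for a congruence subgroup.
\end{thm}

Let $\CF_M$ be the field of modular functions for $\Gamma(M)$ with Fourier coefficients in $\BQ(\mu_M)$, and let $\CF=\bigcup_M\CF_M$. We recall some facts from \cite[Chapter 6]{Sh}. The group $\GL_2^+(\BQ)$ acts on $\CF$ by composition. The action of $\SL_2(\BZ)$ on $\CF_M$ extends to $\GL_2(\BZ/M\BZ)$, and $\diag(1,a)$ acts on Fourier coefficients by $\sigma_a:\zeta\mapsto\zeta^a$. Every element of $\CF_M$ is a quotient of two series with coefficients in $\BZ[\mu_M]$, and its coefficients have bounded denominators if it has no pole on $\CH$.

For $(x,y)\in\BQ^2$ with $0<x<1$, the Siegel function $g_{x,y}$ is a modular unit. Up to a constant and a power of $q$, it equals
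\begin{equation}\label{siegel}
\prod_{n\geq0}(1-e^{2\pi iy}q^{n+x})\prod_{n\geq1}(1-e^{-2\pi iy}q^{n-x}).
\end{equation}
Modulo constants, $g_{x,y}$ depends only on $(x,y)$ modulo $\BZ^2$, and $g_{x,y}\circ\gamma=g_{(x,y)\gamma}$ for $\gamma\in\SL_2(\BZ)$ (see \cite[Chapter 2]{KL}).

\section{Galois orbits of torsion points}

\subsection{}
By \eqref{central}, Theorem~\ref{RM} follows from the next proposition, applied to a point whose order modulo $A(K_0)_\tor$ is $n_0$.

\begin{prop}\label{orbit}
Let $M$ be a finite $G$-module on which every $t(g)$ commutes with $G$. Let $P\in M$ have $d$ conjugates, and let $n$ be the least positive integer such that $nP$ is fixed by $\Gal(\overline\BQ/\BQ^\ab)$.
\begin{enumerate}
\item If $g\in G$ fixes every conjugate of $P$, then $\omega(g)\equiv1\pmod n$.
\item Every prime divisor of $n$ is at most $d+1$.
\item $n\leq C_\epsilon d^{1+\epsilon}$ for every $\epsilon>0$.
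\end{enumerate}
\end{prop}

We may assume that $M$ is generated by the conjugates of $P$. Let $H$ be the stabilizer of $P$, let $E$ be the image of $\widehat\BZ[G]$ in $\End(M)$, and let $R$ be the central subring of $E$ generated by the $t(g)$. Then $n$ is the least positive integer that kills $\sigma\tau-\tau\sigma\in E$ for all $\sigma,\tau\in G$.

\begin{proof}[Proof of (1) and (2)]
If $g$ acts trivially, then $(\omega(g)-1)\sigma^*=t(g\sigma)-t(\sigma)$ is central in $E$ for every $\sigma$. So $\omega(g)-1$ kills all commutators, which proves (1).

Let $\ell\mid n$. The group $M/RP$ has order divisible by $\ell$, since otherwise $G$ would act on the $\ell$-part of $M$ through $R$. Choose $\sigma$ such that $\sigma P$ has order divisible by $\ell$ in $M/RP$, and put $H'=\sigma H\sigma^{-1}$. For $g\in H\cap H'$ we have
\[t(g^{-1}\sigma)P-t(\sigma)P=(\omega(g)^{-1}-1)\sigma^*P,\qquad \sigma^*P\equiv-\sigma P\pmod{RP}.\]
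Hence $\omega(g)\equiv1\pmod\ell$. Let $\bar\omega$ be the reduction of $\omega$ modulo $\ell$. The subgroup $H_1=H\cdot\ker\bar\omega$ is normal in $G$, so it contains $H'$. Therefore
\[\ell-1=[G:H_1]\cdot|\bar\omega(H)|\leq[G:H_1]\,[H:H\cap H']\leq[G:H_1]\,[H_1:H']=d.\qedhere\]
\end{proof}

Part (2) also follows from (1) and Guralnick's theorem on cyclic quotients of transitive groups \cite{G}.

\subsection{}
Applying an idempotent of $R$ to $P$ does not increase the number of conjugates. For each prime power $\ell^k$ exactly dividing $n$, we keep one local factor of $R$ on which the commutators still have exponent $\ell^k$, and we discard all other factors. Thus we may assume that $M=\bigoplus_{\ell\mid n}M_\ell$, that $R_\ell$ is local with maximal ideal $\fm$, and that $P=\sum P_\ell$. We always write $k$ for $v_\ell(n)$.

Let $G_\ell$ be the image of $G$ in $E_\ell^\times$. By Proposition~\ref{orbit}(1), the character $\omega\bmod\ell^k$ factors through $G_\ell$. Let $Y_\ell$ be the normal $\ell$-subgroup of $G_\ell$ formed by the elements congruent to $1$ modulo the radical of $E_\ell$.

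Suppose that $e\in\BZ_\ell[G]$ acts on $M_\ell$ as an idempotent and that $e^*$ acts as $1-e$. Then $t(ex)e=exe$ for all $x$, so
\begin{equation}\label{corner}
eE_\ell e=R_\ell e.
\end{equation}

\begin{lem}\label{structure}
\begin{enumerate}
\item If $g\in G_\ell$ has $\ell$-power order, then $g^\ell\in Y_\ell$.
\item If $\ell$ is odd, then either $E_\ell\simeq M_2(R_\ell)$, or $G_\ell/Y_\ell$ is abelian of order prime to $\ell$.
\item If $E_\ell\simeq M_2(R_\ell)$ and $g\in G$ acts as a scalar $z\in R_\ell$, then $z^2=\omega(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Modulo the radical, $g$ is unipotent and satisfies a quadratic equation over the field $R_\ell/\fm$. So $(g-1)^2$ lies in the radical.

(2) Let $c$ be a complex conjugation and put $e_\pm=(1\pm c)/2$. Then \eqref{corner} applies to $e_\pm$, and both idempotents are nonzero because $E_\ell$ is not commutative. Put $B=e_+E_\ell e_-$ and $B'=e_-E_\ell e_+$. If $bb'=e_+$ for some $b\in B$ and $b'\in B'$, then $b'b$ is a nonzero idempotent of the local ring $R_\ell e_-$. So $b'b=e_-$ and $E_\ell\simeq M_2(R_\ell)$. The same holds with the signs exchanged. In the remaining case, $\fm E_\ell+B+B'$ is a nilpotent ideal, and the quotient is a product of two fields.

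(3) We have $t(g\sigma)=(z-\omega(g)z^{-1})\sigma+\omega(g)z^{-1}t(\sigma)$. So $(z-\omega(g)z^{-1})E_\ell$ consists of scalars, and therefore vanishes.
\end{proof}

Let $S_1$ be the set of prime divisors $\ell\geq7$ of $n$ with $E_\ell\simeq M_2(R_\ell)$. For $\ell\in S_1$, let $\Gamma_\ell$ be the image of $G$ in $\PGL_2(R_\ell)$.

\begin{lem}\label{chief}
Let $\ell\in S_1$.
\begin{enumerate}
\item The group $\Gamma_\ell$ has a normal subgroup $\Gamma_\ell^0$ containing no central chief factor of $\Gamma_\ell$, such that $\Gamma_\ell/\Gamma_\ell^0$ has order at most $3$ or is a dihedral $2$-group.
\item Every square in $G_\ell$ centralizes every chief factor of $G_\ell$ whose order is a power of a prime $p\geq7$ with $p\neq\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The residual representation is absolutely irreducible. By Dickson's classification, the image of $\Gamma_\ell$ modulo $\fm$ is dihedral of order prime to $\ell$, or is $A_4$, $S_4$ or $A_5$, or is $\PSL_2$ or $\PGL_2$ of a finite field of characteristic $\ell$. The chief factors in the kernel of reduction are constituents of the trace-zero adjoint representation. This representation has no trivial constituent. Indeed, when the residual projective image has order prime to $\ell$ it is semisimple without invariants, and otherwise it is irreducible.

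For $\Gamma^0_\ell$ we take the inverse image of the odd part of the rotation subgroup, of $V_4$, of $A_4$, of $A_5$ or of $\PSL_2$, respectively. This proves (1). A chief factor as in (2) lies either in the scalars or in the rotation subgroup of a dihedral group, so $G_\ell$ acts on it by $\pm1$.
\end{proof}

The next lemma supplies the unipotent elements.

\begin{lem}\label{unipotent}
Let $\ell\geq7$ be a prime divisor of $n$ outside $S_1$, and suppose that $\omega(H)\not\subseteq\{\pm1\}$ modulo $\ell$. Then there are $h\in G_\ell$ of order prime to $\ell$, and $u\in Y_\ell$ of order at least $\ell^k$, such that $huh^{-1}=u^\xi$ with $\xi\in\BZ_\ell^\times$ and $\xi^2\not\equiv1\pmod\ell$.
\end{lem}

\begin{proof}
Take $h\in H$ with $\omega(h)\not\equiv\pm1\pmod\ell$, and replace it by its prime-to-$\ell$ component. Then the $\ell$-adic component $\zeta$ of $\omega(h)$ is a root of unity. Since $t(h)P=(1+\zeta)P$ in $M_\ell$, we have $t(h)=1+\zeta$ and $(h-1)(h-\zeta)=0$ in $E_\ell$. We write elements of $E_\ell$ as block matrices with respect to the two eigenspaces of $h$. By \eqref{corner} the diagonal blocks are scalars, so block diagonal elements commute with each other.

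We claim that $Y_\ell$ is generated by elements $u$ with $huh^{-1}=u^\xi$ for some $\xi\in\BZ_\ell$ with $\xi^{\ell-1}=1$ (compare \cite{HR}). Since $h^{\ell-1}=1$ in $G_\ell$, the Frattini quotient of $Y_\ell$ is spanned by eigenvectors of $h$. An eigenvector is a fixed point of a permutation $u\mapsto hu^{1/\xi}h^{-1}$, whose order divides $\ell-1$. This fixed point lifts step by step along the lower $\ell$-central series. Indeed, on each fibre the permutation is an affine map over $\BF_\ell$ of order prime to $\ell$, so it has a fixed point. This proves the claim.

Such a generator $u$ satisfies a monic quadratic equation over $R_\ell$ which is congruent to $(X-1)^2$ modulo $\fm$. So $u^\xi=\alpha u+\beta$ with $\alpha,\beta\in R_\ell$ and $\alpha\equiv\xi\pmod\fm$. Conjugation by $h$ multiplies the two off-diagonal blocks by $\zeta$ and $\zeta^{-1}$, and these are distinct modulo $\ell$. Hence, if $u$ is not block diagonal, then $\xi=\zeta^{\pm1}$ and exactly one off-diagonal block $x$ is nonzero. The diagonal blocks then have $\ell$-power order and equal their own $\xi$-th powers, so they are trivial. Thus $u=1+x$ with $x^2=0$.

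By Lemma~\ref{structure}(2) and the Schur--Zassenhaus theorem, $G_\ell$ is generated by $Y_\ell$ and an abelian subgroup containing $h$. That subgroup is block diagonal. If $\ell^{k-1}$ killed all the blocks $x$ above, then $G_\ell$ would act commutatively on $\ell^{k-1}M_\ell$, contrary to the definition of $k$. So one of the elements $1+x$ has order at least $\ell^k$.
\end{proof}

\subsection{Proof of Proposition~\ref{orbit}(3)}
Fix $j\geq1$ and put $c=6\cdot2^j$. Implied constants may depend on $j$ and on nothing else.

\emph{Step 1: scalars.} Choose $\sigma_1,\dots,\sigma_j\in G$ independently at random. If $\Gamma_\ell/\Gamma_\ell^0$ is a dihedral $2$-group, the probability that no $\sigma_i$ maps to a reflection in it is $2^{-j}$. So we can choose the $\sigma_i$ in such a way that the product of the $\ell^k$ over these exceptional primes is at most $n^{2^{-j}}$. We discard the corresponding components of $P$. This replaces $n$ by a divisor that is at least $n^{1-2^{-j}}$, and from now on $n$, $H$, $d$ and $S_1$ refer to the new point.

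Let $\Gamma$ be the image of $G$ in $\prod_{\ell\in S_1}\Gamma_\ell$, let $Z$ be the kernel of $G\to\Gamma$, and put $\Gamma^0=\Gamma\cap\prod\Gamma_\ell^0$. Each chief factor of $\Gamma$ inside $\Gamma^0$ is a chief factor of some $\Gamma_\ell$ inside $\Gamma^0_\ell$, so it is not central. Hence $[\Gamma,\Gamma^0]=\Gamma^0$.

For $g\in G$, put $a_0=g^6$ and $a_i=a_{i-1}\sigma_ia_{i-1}\sigma_i^{-1}$. The image of $a_0$ in each $\Gamma_\ell/\Gamma_\ell^0$ is trivial or a rotation. So $a_j$ maps into $\Gamma^0$, while $a_j=g^c$ in $\Gamma^\ab$. Thus $c$ kills $\Gamma^\ab$, and
\begin{equation}\label{big}
\omega(Z)\supseteq(\widehat\BZ^\times)^c.
\end{equation}

Divide the prime divisors of $n$ outside $S_1$ into three sets:
\begin{itemize}
\item $S_0$ consists of those with $\ell\leq5$;
\item $S_2$ consists of those $\ell\geq7$ with $\omega(H)\subseteq\{\pm1\}$ modulo $\ell$;
\item $S_3$ consists of the others.
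\end{itemize}
Let $Z'\subseteq Z$ be the kernel of
\[G\longrightarrow\prod_{\ell\in S_1}G_\ell\times\prod_{\ell\in S_2}\BF_\ell^\times/\{\pm1\},\]
where the last factors are given by $\omega$. A scalar that fixes $P_\ell$ is trivial, so $Z\cap H\subseteq Z'$. Hence
\begin{equation}\label{split}
d\geq[Z:Z\cap H]=[Z:Z']\cdot|Z'P|.
\end{equation}
For $\ell\in S_1$ the character $\omega\bmod\ell^k$ is trivial on $Z'$. So \eqref{big} gives
\begin{equation}\label{tame}
[Z:Z']\geq(2c)^{-\nu(n)}\prod_{\ell\in S_1}\varphi(\ell^k)\prod_{\ell\in S_2}(\ell-1).
\end{equation}

\emph{Step 2: elements of $\ell$-power order.} For $\ell\notin S_1$, let $Z'_\ell$ be the image of $Z'$ in $G_\ell$. The group $Z_\ell'\cap Y_\ell$ is a normal $\ell$-subgroup of $G_\ell$. So its orbits on the conjugates of $P_\ell$ all have the same size. This size is a power of $\ell$, and it divides $|Z'P_\ell|$, which divides $|Z'P|$. Since $G_\ell$ acts faithfully on these conjugates, we conclude that
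\begin{equation}\label{divides}
\text{the order of every element of }Z'_\ell\cap Y_\ell\text{ divides }|Z'P|.
\end{equation}

Put $\gamma=1+\ell$ if $\ell$ is odd, and $\gamma=5$ if $\ell=2$. By \eqref{big} there is $g\in Z$ such that $\omega(g)$ has component $\gamma^c$ at $\ell$ and component $1$ at all other primes. Replacing $g$ by its pro-$\ell$ component, we may assume that it generates a pro-$\ell$ group. Lemma~\ref{structure}(3) shows that $g^2\in Z'$. The order of $g^2$ in $G_\ell$ is at least the order of $\gamma^{2c}$ modulo $\ell^k$. So, by Lemma~\ref{structure}(1) and (2), the group $Z'_\ell\cap Y_\ell$ contains an element of order at least $\ell^{k-1}$ if $\ell\in S_2$, and an element of order $\gg\ell^k$ if $\ell\in S_0$.

For $\ell\in S_3$, take $h$ and $u$ as in Lemma~\ref{unipotent}. We claim that $u\in Z'_\ell$. The group $Q=G_\ell/Z'_\ell$ is a quotient of $G/Z'$. By Lemma~\ref{chief}(2), $h^2$ centralizes all chief factors of $Q$ of $\ell$-power order. Since $h$ has order prime to $\ell$, it follows that $h^2$ centralizes the image of $Y_\ell$ in $Q$. Thus $u^{\xi^2-1}$ is trivial in $Q$, and the claim follows.

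\emph{Step 3: conclusion.} The orders found in Step 2 are powers of distinct primes. So \eqref{split}, \eqref{tame} and \eqref{divides} give
\[d\gg(2c)^{-\nu(n)}\varphi(n)\gg n^{1-2^{-j}}.\]
For the original point this yields $d\gg n^{(1-2^{-j})^2}$. As $j$ is arbitrary, the proof is complete.\qed

\section{Product expansions}

\subsection{}
Fix a prime $\ell$. Let $\CO$ be the ring of integers of a finite extension of $\BQ_\ell$, with uniformizer $\pi$, and put $\CD=\CO\otimes\BQ_\ell/\BZ_\ell$. In this section we write multiplicative groups additively. Define
\[\Lambda=\bigcup_M\Big(1+q^{1/M}(\BZ_\ell\otimes\BZ[\mu_M])[[q^{1/M}]]\Big),\]
a torsion-free $\BZ_\ell$-module.

Let $f\in\CF_M^\times$. By the Weierstrass preparation theorem, applied at each prime above $\ell$, the expansion of $f$ is the product of a constant, a quotient of distinguished polynomials in $q^{1/M}$, and a unique element $u(f)\in\Lambda$. The homomorphism $u$ commutes with the Galois action on coefficients, and with the substitutions $z\mapsto az+b$ for $a\in\BQ_{>0}$ and $b\in\BQ$.

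\begin{defn}
Let $\CV$ be the submodule of $\CD\otimes(\CF^\times/\text{constants})$ on which the order of vanishing at every point of $\CH$ is zero in $\CD$. Its elements are called classes. A class has level $M$ if it is fixed by $\Gamma_0(M)$. We denote by $\kappa:\CV\to\CD\otimes_{\BZ_\ell}\Lambda$ the map induced by $u$.
\end{defn}

Thus, for $\CO=\BZ_\ell$, a class is an element $n^{-1}\otimes f$, where $n$ is a power of $\ell$ dividing the order of $f$ at every point of $\CH$. The group $\GL_2^+(\BQ)$ acts on $\CV$.

\begin{lem}\label{injective}
The map $\kappa$ is injective.
\end{lem}

\begin{proof}
Since $\CO$ is free over $\BZ_\ell$, we may take $\CO=\BZ_\ell$. Suppose that $\kappa(n^{-1}\otimes f)=0$, where $f\in\CF_M$ and $M\geq3$. Multiplying $f$ by the $n$-th power of a polynomial in the $j$-invariant, we may assume that it is holomorphic on $\CH$. Normalize its leading coefficient to be $1$. Its $n$-th root $h$ with leading coefficient $1$ is holomorphic on $\CH$, is invariant under a subgroup of finite index, and has coefficients in $\BQ(\mu_M)$.

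Let $v$ be a finite place of $\BQ(\mu_M)$. Write $f=q^aF_vu_v$, where $F_v$ is a polynomial in $q^{1/M}$ with constant term $1$ and with all its roots in the open unit disc, and $u_v$ is a $v$-integral series with constant term $1$. The Tate curve defines a map from the punctured disc to the open modular curve of level $M$, and this map pulls $f$ back to its expansion. So all roots of $F_v$ have multiplicity divisible by $n$. The series $u_v^{1/n}$ is $v$-integral: for $v\nmid\ell$ by the binomial theorem, and for $v\mid\ell$ by hypothesis. Finally, $F_v=1$ for almost all $v$.

Hence $h$ has bounded denominators. Applying Theorem~\ref{UBD} to an integer multiple of $h\Delta^m$ with $m$ large, we get $h\in\CF$. So the class is zero.
\end{proof}

A nonzero element of $\CD\otimes\Lambda$ has a \emph{leading exponent}, namely the largest $a$ such that it can be represented by series congruent to $1$ modulo $q^a$. For $n^{-1}\otimes u$, it is the first exponent at which $u^{1/n}$ has a non-integral coefficient. The leading exponent is multiplied by $m$ under $V_m$, and is unchanged by $\CO^\times$ and by the Galois action.

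From now on we write $U=U_\ell$ and $V=V_\ell$. The operator $V$ is invertible on $\CV$. Let $M$ be prime to $\ell$. As for modular forms, $U+V$ preserves the classes of level $M$, and $U$ maps classes of level $M\ell^j$ to classes of level $M\ell^{\max(j-1,1)}$.

\begin{lem}\label{level}
Let $y$ be a class, and let $M$ be prime to $\ell$.
\begin{enumerate}
\item If $Vy$ has level $M\ell^j$ with $j\geq1$, and $\kappa(y)$ is represented by series in $q$, then $y$ has level $M\ell^{j-1}$.
\item If both $y$ and $Vy$ have level $M$, then $y=0$.
\item If $y$ has level $M\ell$ and $U^2y=0$, then $V^{-1}y+V^{-2}Uy$ has level $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The class $y$ is fixed by $\Gamma_0(M\ell^{j-1})\cap\Gamma^0(\ell)$. By Lemma~\ref{injective} it is also fixed by $z\mapsto z+1$. Together these generate $\Gamma_0(M\ell^{j-1})$.

(2) By Ihara's theorem (see \cite[II.1.4]{Se1}), $\Gamma_0(M)$ and its conjugate by $\diag(\ell,1)$ generate the group of matrices in $\SL_2(\BZ[1/\ell])$ whose lower left entry is divisible by $M$. This group contains $\diag(\ell,\ell^{-1})$, so $V^2y=y$. Comparing leading exponents gives $\kappa(y)=0$.

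(3) Let $W$ be an Atkin--Lehner matrix at $\ell$ for the level $M\ell$. It lies in $\Gamma_0(M)\diag(\ell,1)$, so it acts as $V$ on classes of level $M$. The trace of $y|W$ down to level $M$ is $y'=y|W+Uy$ (see \cite{AL}). Therefore $Vy'=y+(Uy)|W$. The same formula applied to $Uy$ shows that $(Uy)|W$ has level $M$ and that $V((Uy)|W)=Uy$. Hence $y'=V^{-1}y+V^{-2}Uy$.
\end{proof}

\subsection{}
For a root of unity $\xi$, write $[\xi]$ for the element $1-\xi q$ of $\Lambda$. Call a finite sum $\lambda=\sum e_\xi[\xi]$, with $e_\xi\in\CO$ and distinct $\xi$, \emph{primitive} if some $e_\xi$ is a unit.

\begin{lem}\label{independent}
\begin{enumerate}
\item If $\lambda$ is primitive, then $\pi^{-1}\lambda\neq0$ in $\CD\otimes\Lambda$.
\item Let $\lambda_m$ $(m\geq1)$ be primitive sums, supported on a common finite set, such that the $\pi^{-1}\lambda_m$ have the same leading exponent. If $b_m\in\CD$ have bounded order and $\sum b_mV_m\lambda_m=0$, then all $b_m$ are zero.
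\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to show that if $\prod(1-\xi q)^{e_\xi}=h^\ell$ with $e_\xi\in\BZ$ and $h\in\Lambda$, then $\ell$ divides every $e_\xi$. We may take all $e_\xi\geq0$. The coefficients of $h$ are algebraic integers in a fixed number field. Each conjugate of $h$ is bounded on the complex unit disc, so its coefficients tend to zero. Hence $h$ is a polynomial, and the assertion follows.

(2) Otherwise, after multiplying by a power of $\pi$, the $b_m$ are killed by $\pi$ and are not all zero. The term with the least $m$ such that $b_m\neq0$ then has a smaller leading exponent than all the others.
\end{proof}

Let $\chi$ be a primitive Dirichlet character of conductor $\ff>1$ with values in $\CO$. Write $\bar\chi=\chi^{-1}$, extend both characters by zero, and put
\[\zeta=e^{2\pi i/\ff},\qquad \tau=\sum_{a\bmod\ff}\bar\chi(a)[\zeta^a].\]
Because $\chi$ is primitive, $\sum_a\bar\chi(a)[\zeta^{ab}]=\chi(b)\tau$ for every integer $b$.

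\begin{defn}
A class $y$ has type $\chi$ if $\kappa(y)=\sum_{m\geq1}b_mV_m\tau$ with $b_m\in\CD$ of bounded order. The $b_m$ are called the exponents of $y$.
\end{defn}

By Lemmas \ref{injective} and \ref{independent}, a class of type $\chi$ and its exponents determine each other. The operator $U_p$ sends $1-xq^m$ to $1-x^pq^m$ if $p\nmid m$, and to $(1-xq^{m/p})^p$ if $p\mid m$. Hence $U_p$ and $V_p$ preserve the type, and they act on exponents by
\begin{equation}\label{action}
(U_pb)_m=\begin{cases}pb_{pm}+\chi(p)b_m&\text{if }p\nmid m,\\ pb_{pm}&\text{if }p\mid m,\end{cases}
\qquad (V_pb)_m=b_{m/p},
\end{equation}
where $b_{m/p}=0$ if $p\nmid m$.

\begin{lem}\label{ramified}
Suppose that $s=v_\ell(\ff)\geq1$. Put $\delta=1$ if $s=1$, and $\delta=\chi(1+\ff/\ell)-1$ if $s\geq2$. Let $y$ have type $\chi$, and let $M$ be prime to $\ell$.
\begin{enumerate}
\item If $y$ has level $M$, then $y=0$.
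\item If $y$ has level $M\ell$, then $\delta y=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{action} we have $(Ub)_m=\ell b_{\ell m}$ for all $m$.

(1) We may assume that $\ell y=0$. Then $Uy=0$, so $Vy=(U+V)y$ has level $M$. Now apply Lemma~\ref{level}(2).

(2) When $s\geq2$, the number $\chi(1+\ff/\ell)$ is a primitive $\ell$-th root of unity. So $\delta$ divides $\ell$ in all cases. Suppose that $\delta y\neq0$. After multiplying $y$ by a power of $\pi$, we may assume that $\delta y\neq0=\pi\delta y$. Then $\delta Uy=0$ and $U^2y=0$, so $y'=V^{-1}y+V^{-2}Uy$ has level $M$ by Lemma~\ref{level}(3). It is enough to prove that
\begin{equation}\label{goal}
\delta b_m=0\quad\text{whenever }\ell\nmid m.
\end{equation}
Indeed, $\delta y'=V^{-1}(\delta y)$ then has type $\chi$ and vanishes by (1), which is a contradiction. To prove \eqref{goal}, we use the fact that $Vy'=y+V^{-1}Uy$ is invariant under $z\mapsto z+1/\ell$.

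First let $\ell$ be odd. Then $\pi\delta$ divides $\ell$, so $Uy=0$. With $\xi=e^{2\pi i/\ell}$, the invariance gives
\[\sum_{\ell\nmid m}b_mV_m\big(\tau(\xi^mq)-\tau(q)\big)=0.\]
For $\ell\nmid m$ we have $\tau(\xi^mq)-\tau(q)=\delta\lambda_m$ with $\lambda_m$ primitive. For $s=1$, this holds because $\tau(\xi^mq)$ involves roots of unity of order prime to $\ell$ and $\tau(q)$ does not. For $s\geq2$, it holds because $x\mapsto\chi(1+x\ff/\ell)$ is a nontrivial character of $\BF_\ell$. The $\lambda_m$ are Galois conjugate up to units of $\CO$. So Lemma~\ref{independent}(2) gives \eqref{goal}.

Now let $\ell=2$. Then $s\geq2$, $\delta=-2$ and $\tau(-q)=-\tau(q)$. Let $\tau'$ be the analogue of $\tau$ for the component of $\chi$ of odd conductor, with $\tau'=[1]$ if that component is trivial. The $2$-component of $\chi$ is trivial modulo $\pi$, and $[\xi]+[-\xi]=V[\xi^2]$. Therefore
\[\tau\equiv\alpha V^s\tau'+\beta V^{s-1}\tau',\qquad \tau'(-q)-\tau'(q)\equiv\gamma V\tau'\pmod\pi,\]
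with $\alpha,\beta,\gamma\in\CO^\times$. Under $q\mapsto-q$, the element $\kappa(y)$ changes by
\[\sum_{m\text{ odd}}2b_m(\alpha V_{2^sm}\tau'+\beta V_{2^{s-1}m}\tau').\]
On the other hand, $\kappa(V^{-1}Uy)=\sum_m2b_{2m}V_m(\alpha V^{s-1}\tau'+\beta V^{s-2}\tau')$. This is unchanged if $s\geq3$. If $s=2$, it changes by a combination of the $V_{2m}\tau'$ with $m$ odd. The two changes cancel. Comparing the coefficients of $V_{2^sm}\tau'$, by Lemma~\ref{independent}(2), gives \eqref{goal}.
\end{proof}

\section{Torsion points over abelian fields}

\begin{prop}\label{abelian}
Let $K$ be an abelian number field of degree $d$. For every $N$, we have
\[6\,w(K)\,(2d)^8\cdot J_0(N)(K)_\tor\subseteq\CC_0(N).\]
\end{prop}

\subsection{}
Fix a prime $\ell$, and let $\CO$ contain the values of all characters of $\Gal(K/\BQ)$. The curve $X_0(N)$ has a rational point. So every $Q\in J_0(N)(K)$ killed by a power $n$ of $\ell$ is the class of a $K$-rational divisor $D$, and $nD=\dv(f)$ with $f\in K(X_0(N))$. Setting $\iota(Q)=n^{-1}\otimes f$, we obtain a homomorphism
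\[\iota:\CO\otimes J_0(N)(K)[\ell^\infty]\longrightarrow\CV.\]
Its values have level $N$. It commutes with the Galois action, takes $T_p$ to $U_p+V_p$, and takes $U_p$ to $U_p$.

By a \emph{unit class of level $M$} we mean a $\CD$-linear combination of modular units on $X_0(M)$ defined over $K$.

\begin{lem}\label{cusp}
If $\iota(Q)$ is a unit class of level $N$, then $24w(K)Q\in\CO\otimes\CC_0(N)$.
\end{lem}

\begin{proof}
We may take $\CO=\BZ_\ell$. With $D$ and $f$ as above, and after enlarging $n$, we have $f=gh^n$. Here $g$ is a modular unit on $X_0(N)$ over $K$, and $h\in\CF_M$ for some multiple $M$ of $N$ with $K\subseteq\BQ(\mu_M)$. We normalize all three functions to have leading coefficient $1$. Then $h$ has coefficients in $K$.

The group $\Gamma_0(N)$ acts on $h$ through a character $\theta$ of its image in $\SL_2(\BZ/M\BZ)$. This image is generated by diagonal matrices and by upper and lower unipotent matrices. A diagonal matrix commutes with every $\diag(1,a)$, and $h$ is fixed by $\diag(1,a)$ when $\sigma_a$ is trivial on $K$. So the values of $\theta$ on diagonal matrices lie in $K$. Each of the unipotent generators is conjugate to its $x^2$-th power for all $x\in(\BZ/M\BZ)^\times$. So the values of $\theta$ on them have order dividing $24$.

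Hence $h^{24w(K)}$ is a function on $X_0(N)$, and the divisor $24w(K)D-\dv(h^{24w(K)})$ is supported on the cusps.
\end{proof}

Let $\chi$ be a nontrivial character of $\Gal(K/\BQ)$, regarded as a primitive Dirichlet character of conductor $\ff$.

\begin{lem}\label{unit}
For every $b\in\CD$ there is a unit class $\eta(b)$ of level $\ff^2$ and type $\chi$ whose exponents are $\bar\chi(m)b$.
\end{lem}

\begin{proof}
Consider the element
\[\eta=\sum_{x,y\in(\BZ/\ff\BZ)^\times}\bar\chi(xy)\otimes g_{x/\ff,\,y/\ff}(\ff z)\]
of $\CO\otimes(\CF^\times/\text{constants})$. A matrix in $\Gamma_0(\ff^2)$ with upper left entry $a$ replaces $(x,y)$ by $(ax,a^{-1}y)$, so it fixes $\eta$. The Galois group acts on $\eta$ through $\chi$. Hence $\eta$ is an $\CO$-linear combination of units which are fixed, modulo constants, by $\Gamma_0(\ff^2)$ and by $\Gal(\overline\BQ/K)$. A power of each such unit is, up to a constant, a unit on $X_0(\ff^2)$ over $K$. By \eqref{siegel} we have $u(\eta)=2\sum_m\bar\chi(m)V_m\tau$. Since $\CD$ is divisible, we may take $\eta(b)=b'\eta$ with $2b'=b$.
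\end{proof}

For $P\in J_0(N)(K)[\ell^\infty]$, put $P_\chi=\sum_{\sigma\in\Gal(K/\BQ)}\bar\chi(\sigma)\otimes\sigma P$. The Galois group acts on $P_\chi$ through $\chi$.

\begin{lem}\label{type}
The class $\iota(2P_\chi)$ has type $\chi$.
\end{lem}

\begin{proof}
Replacing $P$ by a trace, we may assume that $K$ is the subfield of $\BQ(\mu_\ff)$ cut out by $\chi$. Write $\iota(P)=n^{-1}\otimes f$. Since $\chi$ is primitive, the wild inertia group at $\ell$ in $\Gal(\BQ(\mu_\ff)/K)$ has order at most $2$. For an extension that is tamely ramified above $\ell$, the trace is surjective on $\ell$-adic integers. By successive approximation, the norm is then surjective on power series with constant term $1$.

Hence $u(f)^2$ is the norm of a series $u'\in1+q(\BZ_\ell\otimes\BZ[\zeta])[[q]]$. The $\zeta^a$ span $\BZ[\zeta]$, so $u'=\sum_{m,a}e_{m,a}V_m[\zeta^a]$ with $e_{m,a}\in\BZ_\ell$. Therefore
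\[\kappa(\iota(2P_\chi))=n^{-1}\sum_{b\bmod\ff}\bar\chi(b)\,\sigma_bu'=\sum_m\Big(n^{-1}\sum_ae_{m,a}\chi(a)\Big)V_m\tau.\qedhere\]
\end{proof}

\subsection{Proof of Proposition~\ref{abelian}}
Let $P\in J_0(N)(K)[\ell^\infty]$. We have $dP=\sum_\chi P_\chi$, and the term with $\chi$ trivial is cuspidal by Theorem~\ref{NN}(1). Fix a nontrivial $\chi$ and put $c=\iota(2d^2P_\chi)$. We shall prove that
\begin{equation}\label{claim}
(2d)^5c\text{ is a unit class of level }N.
\end{equation}
By Lemma~\ref{cusp} this is enough, because $d\cdot2d^2\cdot(2d)^5\cdot24=6(2d)^8$. Let $b_m$ be the exponents of $c$, which exist by Lemma~\ref{type}.

\emph{Step 1: the primes $p\neq\ell$.} Suppose first that $p\mid\ff$, and choose $\sigma$ in an inertia group at $p$ with $\chi(\sigma)\neq1$. Then $\chi(\sigma)-1$ divides $d$. If $p\nmid N$, then \eqref{ES} gives $c=0$, and we are done. So we may assume that every such $p$ divides $N$. Then \eqref{bad} gives $U_p^{v_p(N)}c=0$.

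We claim that
\begin{equation}\label{rec}
b_{pm}=\bar\chi(p)b_m\quad\text{if }p\nmid N\ell,\text{ or if }p\mid N,\ p\neq\ell\text{ and }v_p(m)>v_p(N).
\end{equation}
There are three cases.
\begin{itemize}
\item If $p\nmid N\ell$, then \eqref{ES} gives $(U_p+V_p)b=(\chi(p)+p\bar\chi(p))b$. The claim follows from \eqref{action} by induction on $v_p(m)$.
\item If $p\mid\ff$, then $U_p^{v_p(N)}b=0$ shows that both sides of \eqref{rec} vanish.
\item If $p\mid N$ and $p\nmid\ff$, put $v=v_p(N)$ and $x=U_p^v(U_p-p\bar\chi(p))b$. By \eqref{bad} we have $(U_p-\chi(p))x=0$, and so \eqref{action} gives $x_m=0$ whenever $p\mid m$. For such $m$ we have $x_m=p^{v+1}(b_{p^{v+1}m}-\bar\chi(p)b_{p^vm})$, which proves the claim.
\end{itemize}

Put $N_1=\prod_{p\mid N,\,p\neq\ell}p^{v_p(N)+1}$ and $\beta=\prod_p(1-\bar\chi(p)V_p)\,b$, the last product being over all primes. By \eqref{rec}, the sequence $\beta$ is supported on the integers $\ell^ia$ with $i\geq0$ and $a\mid N_1$. Define
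\[E_i=\sum_{a\mid N_1}V_a\,\eta(\beta_{\ell^ia}).\]
By M\"obius inversion,
\begin{equation}\label{sum}
\kappa(c)=\sum_{i\geq0}V^i\kappa(E_i).
\end{equation}
Write $r=v_\ell(N)$, $s=v_\ell(\ff)$ and $M=N_1(\ff/\ell^s)^2$. Then $M$ is a multiple of $N/\ell^r$ with the same prime divisors. Each $E_i$ is a unit class of level $M\ell^{2s}$.

\emph{Step 2: the prime $\ell$.} It remains to show that the sum \eqref{sum} is essentially finite. Put $c_0=c$ and $c_{i+1}=V^{-1}(c_i-E_i)$. All the $c_i$ have type $\chi$. By Lemma~\ref{level}(1),
\begin{equation}\label{lower}
\text{if }c_i\text{ has level }M\ell^j\text{ with }j\geq\max(2s,1),\text{ then }c_{i+1}\text{ has level }M\ell^{j-1}.
\end{equation}

Suppose that $s=0$. Then $c_r$ has level $M$. So $Vc_{r+1}=c_r-E_r$ has level $M$, and by \eqref{lower} so does $c_{r+1}$. Lemma~\ref{level}(2) gives $c_{r+1}=0$. Hence $c=\sum_{i\leq r}V^iE_i$ is a unit class of level $M\ell^r$.

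Suppose that $s\geq1$. If $r=0$, then $c=0$ by Lemma~\ref{ramified}(1). Otherwise put $j=\min(r,2s-1)$. By \eqref{lower} the class $c_{r-j}$ has level $M\ell^j$, so $U^{j-1}c_{r-j}$ has level $M\ell$. Its exponents are $\ell^{j-1}b_{\ell^{r-1}m}$, and Lemma~\ref{ramified}(2) shows that they are killed by $\delta$. Since $\bar\chi(\ell)=0$, the exponents of $E_i$ are the $b_{\ell^im}$ at the indices $m$ prime to $\ell$, and are zero elsewhere. Therefore $\delta\ell^{j-1}E_i=0$ for $i\geq r-1$, and
\[\delta\ell^{j-1}c=\sum_{i\leq r-2}V^i(\delta\ell^{j-1}E_i)\]
is a unit class of level $M\ell^{r+2s-2}$.

\emph{Step 3: return to level $N$.} Take the trace down to $\Gamma_0(N)$. This sends unit classes to unit classes, and it multiplies $c$ by the index. The index is prime to $\ell$ if $s\leq1$, and its $\ell$-part is $\ell^{2s-2}$ if $s\geq2$. So $c$ itself is a unit class of level $N$ when $s\leq1$, and $\ell^{4s-3}c$ is one when $s\geq2$.

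Finally, the order of $\chi$ divides $d$, so $\ell^{s-1}$ divides $2d$ when $s\geq2$. In that case $4s-3\leq5(s-1)$, and \eqref{claim} follows.\qed

\section{Proofs of Theorems \ref{main} and \ref{one}}

\subsection{Proof of Theorem~\ref{main}}
Let $n_0$ be the exponent given by Theorem~\ref{RM} for $A=J_0(N)$. Then $n_0J_0(N)(K)_\tor$ is contained in $J_0(N)(K_0)$, and $w(K_0)=w(K)$. By Proposition~\ref{abelian},
\[n\ \text{ divides }\ 6\,w(K)\,(2d_0)^8\,n_0.\]
Since $n_0$ divides $w(L)$, this proves (3). We have $\varphi(w(K))\leq d$, so $w(K)\ll d^{3/2}$. Theorem~\ref{RM} gives $n_0\ll d^{3/2}$, and (1) follows.

If $d=1$, then $n=1$ by Theorem~\ref{NN}(1). If $d\geq2$, then all prime divisors of $6d_0$, of $w(K)$ and of $n_0$ are at most $d+1$. This proves (2).\qed

\subsection{Proof of Theorem~\ref{one}}
(1) Let $\ell\nmid2[L:\BQ]$. The finite group $J_1(N)(L)[\ell^\infty]$ is the direct sum of its isotypic components under $\Gal(L/\BQ)$. Each irreducible constituent over $\overline\BF_\ell$ occurs in the reduction of the representation attached to a newform. So it has dimension one, or it is odd of dimension two.

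A constituent of the second kind is the reduction of an odd irreducible complex representation of $\Gal(L/\BQ)$, whose space of $\Gal(L/K)$-invariants has the same dimension. By \cite[Corollary 10.2]{KW}, this representation comes from a newform of weight one. By hypothesis it has no nonzero invariants. Hence $J_1(N)(K)[\ell^\infty]$ lies in the components with one-dimensional constituents, on which the Galois action is abelian. It is therefore defined over $\BQ(\mu_m)$, where $m$ is the conductor of $K_0$.

Suppose in addition that $\ell$ does not divide $m\prod_{p\mid m}(p^2-1)$. By Theorem~\ref{NN}(2), the pull-back of this group to $J_1(Nm)$ is cuspidal. The degree of $X_1(Nm)\to X_1(N)$ is prime to $\ell$, so pushing forward proves (1).

(2) Let $\rho$ be the Artin representation of the given form. For large $\ell$, its reduction $\bar\rho$ at a prime above $\ell$ is absolutely irreducible and has a nonzero vector fixed by $\Gal(\overline\BQ/K)$. Multiply the form by an Eisenstein series of weight one and level $\ell$ that is congruent to $1$. The lifting lemma of Deligne and Serre \cite[Lemme 6.11]{DS} then shows that $\bar\rho$ is attached to a maximal ideal $\fm$ of the Hecke algebra of $J_1(N_0\ell)$.

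The module $J_1(N_0\ell)[\fm]$ is nonzero, and all its constituents are isomorphic to $\bar\rho$ (see \cite[II.14]{M}). So it has a submodule isomorphic to $\bar\rho$, which contains a $K$-rational point of order $\ell$. As $\bar\rho$ is absolutely irreducible, no nonzero point of this submodule is defined over $\BQ^\ab$. In particular the point is not cuspidal.\qed

\begin{thebibliography}{99}

\bibitem{AL} A.~O.~L. Atkin and J. Lehner, \emph{Hecke operators on $\Gamma_0(m)$}, Math. Ann. 185 (1970), 134--160.

\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 409--468.

\bibitem{CP} P.~L. Clark and P. Pollack, \emph{Pursuing polynomial bounds on torsion}, Israel J. Math. 227 (2018), 889--909.

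\bibitem{DS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 507--530.

\bibitem{G} R. Guralnick, \emph{Cyclic quotients of transitive groups}, J. Algebra 234 (2000), 507--532.

\bibitem{HR} W. Herfort and L. Ribes, \emph{On automorphisms of free pro-$p$-groups I}, Proc. Amer. Math. Soc. 108 (1990), 287--295.

\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009), 485--504.

\bibitem{KL} D. Kubert and S. Lang, \emph{Modular Units}, Springer, 1981.

\bibitem{M} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

\bibitem{Me} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

\bibitem{N} F. Najman, P. Nie, J. Wei, W. Zhu and K. Zou, \emph{Rational torsion of modular Jacobians}, arXiv:2612.16634.

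\bibitem{Oh} M. Ohta, \emph{Eisenstein ideals and the rational torsion subgroups of modular Jacobian varieties II}, Tokyo J. Math. 37 (2014), 273--318.

\bibitem{R} Y. Ren, \emph{Quadratic torsion subgroups of modular Jacobian varieties}, arXiv preprint, 2019.

\bibitem{Ri} K. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976), 751--804.

\bibitem{Se1} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Se2} J.-P. Serre, \emph{R\'esum\'e des cours de 1985--1986}, in \emph{\OE uvres} IV, Springer, 2000.

\bibitem{Sh} G. Shimura, \emph{Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton University Press, 1971.

\bibitem{Y} H. Yoo, \emph{The rational torsion subgroup of $J_0(N)$}, Adv. Math. 426 (2023); arXiv:2106.01020.

\end{thebibliography}

\end{document}
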